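# Linear eigenvalue statistics of random regular graphs for every degree and at the sharp Sobolev exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dumitriu, Johnson, Pal and Paquette found the limiting fluctuations of linear eigenvalue statistics in the permutation model of random regular graphs, for analytic test functions and degree $n^{o(1)}$. We prove their limit theorems with no restriction on the growth of the degree, and for every test function that is $W^{s,1}$ near $[-2,2]$ for some $s>1$. The statement is false for $s=1$. The main step is a local Kesten–McKay law with error $O(1/(n\eta))$ and exponential tails, uniform in the degree.

## 1. Introduction

Let $d\ge2$, and let $\pi_1,\dots,\pi_d$ be independent uniform permutations of $[n]$, with matrices $P_i$. Put
$$q=2d-1,\qquad t=q^{-1/2},\qquad H=t\sum_{i=1}^d(P_i+P_i^T).$$
Then $H$ is the normalized adjacency matrix of a random $2d$-regular multigraph. Its eigenvalues are $t+t^{-1}=\lambda_1\ge\dots\ge\lambda_n$. Let $\mu_d$ be the Kesten–McKay law of degree $2d$, scaled to $[-2,2]$. We study
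$$N_n(f)=\sum_{j=2}^n f(\lambda_j)-(n-1)\int f\,d\mu_d .$$
For $z=E+\mathrm i\eta$ with $\eta>0$, let $G=(H-z)^{-1}$, let $g$ be the Stieltjes transform of $\mu_d$, and put $X(z)=\operatorname{Tr}G-ng$.

### Previous results

The main theorems of [DJPP] give limit laws in two cases.

* For fixed $d$, the function $f$ must be bounded and analytic in a Bernstein ellipse of radius $2q^\alpha$ with $\alpha>2$ (Theorem 35).
* For $d\to\infty$, one needs $d=n^{o(1)}$, and $f$ must be entire and satisfy approximation conditions tied to the growth of $d$ (Theorem 39).

Johnson [J] treated uniform simple regular graphs, with $\alpha>3/2$ for fixed degree and entire functions for slowly growing degree. Dumitriu and Zhu [DZ] treated biregular bipartite graphs with analytic test functions. Lee [L] recently proved a mesoscopic central limit theorem at fixed degree, for band-limited test functions on scales $\gg1/\log n$. I know of no earlier limit theorem for $N_n(f)$ with $d\ge 2$ that covers finitely smooth test functions, even at fixed degree.

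Local laws are known for degrees $\gg(\log n)^4$ [BKY], for fixed degree [BHY, HY], and for random lifts [HX]. For uniform simple graphs of fixed degree, Huang, McKenzie and Yau [HMY] proved $|X(z)|\le n^{o(1)}/\eta$ in the spectrum. Because of the factor $n^{o(1)}$, this bound does not give tightness of linear statistics, whose fluctuations have order one.

### New results

For $0<\beta\le1$, let $\mathcal F_\beta$ consist of the compactly supported, absolutely continuous real functions with
$$\|f\|_\beta:=\|f'\|_{L^1}+\sup_{a\ne0}|a|^{-\beta}\|f'(\cdot+a)-f'\|_{L^1}<\infty .$$
Call $f:\mathbb R\to\mathbb R$ *admissible* if it agrees near $[-2,2]$ with a member of some $\mathcal F_\beta$. This includes every function that is $W^{s,1}$, $H^s$ or $C^s$ near $[-2,2]$ for some $s>1$. It also includes $|x-a|^b$ for all $a\in\mathbb R$ and $b>0$, and so covers the graph energy $\sum|\lambda_j|$.

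Put
$$c_k(f)=\frac1\pi\int_0^\pi f(2\cos\theta)\cos k\theta\,d\theta,\qquad Z(f)=\sum_{k\ge1}c_k(f)Z_k,$$
where the $Z_k$ are as follows.

* If $d$ is fixed, let $a(d,k)=q^k+1$ for odd $k$ and $a(d,k)=q^k+q$ for even $k$. Let $C_j$ be independent Poisson variables with means $a(d,j)/2j$. Set $Z_k=t^k\big(\sum_{j\mid k}2jC_j-a(d,k)\big)$.
* If $d\to\infty$, the $Z_k$ are independent Gaussians with mean $\mathbf 1_{k\text{ even}}$ and variance $2k$.

**Theorem 1.** *Let $d=d(n)\ge2$ be constant, or tend to infinity at any rate.*

*(a) For every admissible $f$, $N_n(f)$ converges in law to $Z(f)$. In particular, if $d\to\infty$,*
$$N_n(f)\Rightarrow\mathcal N\Big(\frac{f(2)+f(-2)}4-\frac{c_0(f)}2,\ \sum_{k\ge1}2k\,c_k(f)^2\Big).$$

*(b) For each $\beta$, the processes $N_n$ indexed by the unit ball of $\mathcal F_\beta$ converge in law, in the supremum norm, to a version of $Z$.*

*(c) There is an $f\in W^{1,1}(\mathbb R)$, supported in $[-2,2]$, such that $N_n(f)-a_n$ is not tight for any constants $a_n$.*

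Thus the exponent is sharp in the scale $W^{s,1}$. I do not claim sharpness in the scales $H^s$ or $C^s$.

For the local law, write $|G|_\infty=\max_{x,y}|G_{xy}|$. For $0<\varepsilon\le1/4$, put
$$\mathcal D=\{z:\ |E|\le2.2,\ \ 0<\eta\le n,\ \ n\eta|z^2-4|^{1/2}\ge n^\varepsilon\}.$$

**Theorem 2.** *There are absolute constants $C,c>0$, and events $\Omega=\Omega(n,d,\varepsilon)$, with the following property. For all $D>0$, $n\ge n_0(\varepsilon,D)$, $d\ge2$, $z\in\mathcal D$ and $s\ge0$, we have $\mathbb P(\Omega)\ge1-n^{-1/2}$ and*
$$\mathbb P\Big(\Omega,\ |X(z)|\ge\frac{s}{\min(\eta,1)}\Big)\le Ce^{-cs}+n^{-D},\qquad \mathbb P\big(\Omega,\ |G(z)|_\infty>10\big)\le n^{-D}.$$

### Inputs and credit

The proof of Theorem 2 is self-contained. Theorem 1 uses two known results.

**(I1)** [CGTV, Corollary 3.5]. For an arbitrary sequence $d(n)\ge2$, $\max_{j\ge2}|\lambda_j|\to2$ in probability.

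**(I2)** [DJPP, Corollary 19, Proposition 32, Remark 36]. Let $\Gamma_k(x)=2T_k(x/2)+(2d-2)t^k\mathbf 1_{k\text{ even}}$ for $k\ge1$, where $T_k$ is the Chebyshev polynomial. Then $\int\Gamma_k\,d\mu_d=0$ and $\operatorname{Tr}\Gamma_k(H)=t^k\sum_w\operatorname{fix}(w)$. Here $w$ runs over the $a(d,k)$ cyclically reduced words of length $k$ in the $\pi_i^{\pm1}$, and $\operatorname{fix}$ counts fixed points. For fixed $d$, the sums $\sum_w\operatorname{fix}(w)$ converge jointly in law to $\sum_{j\mid k}2jC_j$.

Several ideas come from earlier work. Switching estimates for resolvents and the induction on scales come from [BKY]. Comparison with the tree resolvent, and resampling the boundary of a ball, come from [BHY, HY, HMY]. Exact formulas for a single switching are also central in [HHW]. Tangles are due to Friedman [F]. Extending a limit theorem to rough functions through resolvent bounds follows [S, SW].

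The new step combines the quadratic identity (7) with an exponentially weighted estimate. This gives the optimal averaged bound from one switching, for all $d$ at once.

## 2. Preliminaries

Fix $\varepsilon$. We take $n$ large in terms of $\varepsilon$ and other fixed parameters, but never in terms of $d$ or $z$. Constants $C,c$ are absolute unless subscripted. A quantity is *negligible* if it is $O(n^{-D})$ for every $D$, uniformly in $d$ and $z$. A statement holds *overwhelmingly on $\Omega$* if the probability that $\Omega$ occurs and the statement fails is negligible.

Let $m$ solve $m^2+zm+1=0$ with $|m|<1$. Put
$$u=t^2m^2,\qquad \kappa=|1-m^2|,\qquad h=\frac1{n\min(\eta,1)}.$$
Then $g=m/(1-u)$, $|u|\le1/3$, $|g|\le3/2$ and $2dt^2=1+t^2$. On $\mathcal D$,
$$\operatorname{Im}g\le3\kappa,\qquad \kappa h\ge\frac1{2n},\qquad h\le4n^{-\varepsilon}\kappa,\qquad \eta\ge\frac1n. \tag{1}$$
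These follow from $\operatorname{Im}g\le3\operatorname{Im}m\le3\kappa$, from $\kappa\ge1-|m|^2\ge\eta|m|$, and from $\kappa=|m||z^2-4|^{1/2}$. We also use
$$\sum_{v'}|G_{vv'}|^2=\frac{\operatorname{Im}G_{vv}}\eta,\qquad \frac1n\sum_{v'}G_{vv'}=\frac1{n(\lambda_1-z)}=O(t/n). \tag{2}$$
The first identity gives $\eta|(G^2)_{vv'}|\le|G|_\infty$.

### Switchings and tangles

Write $\omega=(\pi_1,\dots,\pi_d)$ and $\pi_{-i}=\pi_i^{-1}$. A directed edge is a pair $e=(x,i)$ with $i\in\{\pm1,\dots,\pm d\}$. Its tail is $x$, its head is $y=\pi_ix$, and its reversal is $-e=(y,-i)$. Loops and double edges count as cycles.

Given also $x'$, put $e'=(x',i)$ and $y'=\pi_ix'$. *Switching* $e$ and $e'$ replaces $\pi_i$ by $\pi_i\circ(x\,x')$. In the resulting configuration $\tilde\omega$, the edges $xy,x'y'$ have become $xy',x'y$.

Unless stated otherwise, $i,x,x'$ are uniform and independent, and $\langle\cdot\rangle$ averages over them with $\omega$ fixed. The map $(\omega,i,x,x')\mapsto(\tilde\omega,i,x,x')$ is a measure-preserving involution. A tilde denotes composition with it.

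Let $\gamma=\varepsilon/1000$. In the *dense case* $d>n^\gamma$, let $\Omega$ be the whole space.

In the *sparse case* $d\le n^\gamma$, let $\ell$ be the least integer with $q^\ell\ge n^\gamma$, and put $R=6\ell$. Then
$$q^\ell\le2n^{2\gamma},\qquad (2d)^\ell\le n^{5\gamma},\qquad (2d)^{3R+1}\le n^{1/40}.$$
A *tangle* is a connected subgraph with at most $R$ edges and more edges than vertices. Let $\Omega$ be the event that there is no tangle. A vertex is *special* if it lies in a connected subgraph that has at most $R+1$ edges and contains a cycle.

**Lemma 3.** *In the sparse case:*

*(a) $\mathbb P(\Omega)\ge1-n^{-1/2}$.*

*(b) If $\omega\in\Omega$ and at least one of $x,x'$ is not special, then $\tilde\omega\in\Omega$.*

*(c) Except with negligible probability, there are at most $n^{1/5}$ special vertices.*

*Hence, in both cases, $\mathbb P(\tilde\omega\notin\Omega\mid\omega)\le t/n$ overwhelmingly on $\Omega$.*

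*Proof.* Any $k$ distinct prescribed labelled edges are present with probability at most $1/(n)_k$, where $(n)_k$ is the falling factorial.

(a) A minimal tangle is a subdivided theta, dumbbell or figure eight, with $k\le R$ edges and $k-1$ vertices. There are $O(k^2)$ shapes. The expected number of minimal tangles is therefore at most $CR^3(2d)^R/n$.

(b) A tangle in $\tilde\omega$ must contain a new edge. Add the other new edge if it is absent, and then replace both new edges by the old ones. The result is a subgraph of $\omega$ with at most $R+1$ edges, and at least as many edges as vertices. Each component contains $e$ or $e'$.

If this subgraph is connected, it contains a cycle. If it has two components, neither is a tangle, so each has exactly as many edges as vertices and contains a cycle. In both cases $x$ and $x'$ are special.

(c) The probability of having $k$ vertex-disjoint cycles of length at most $R+1$ is at most $(2d)^{(R+2)k}/k!$. This is negligible for $k=\lceil n^{1/10}\rceil$. Every special vertex is within distance $R+1$ of a maximal disjoint family of such cycles, which proves (c).

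The final claim follows since $n^{-8/5}\le t/n$ in the sparse case. ∎

### Edge variables

Let $Q_0=\begin{pmatrix}1&tm\\tm&1\end{pmatrix}$. For an edge $e$ from $x$ to $y$, define
$$S_e=\begin{pmatrix}a_e&b_e\\b_e&a_{-e}\end{pmatrix}=Q_0\begin{pmatrix}G_{xx}&G_{xy}\\G_{xy}&G_{yy}\end{pmatrix}Q_0-mQ_0 .$$
This matrix would vanish on the infinite tree. With $W_x=G_{xx}-g$ and $W_{xy}=G_{xy}+tmg$, we have
$$a_e=W_x+2tmW_{xy}+uW_y,\qquad b_e=(1+u)W_{xy}+tm(W_x+W_y).$$
Eliminating $W_{xy}$ gives
$$(1+u)a_e=(1-u)(W_x-uW_y)+2tm\,b_e. \tag{3}$$
The identity $HG=I+zG$ gives $t\sum_iW_{x,\pi_ix}=zW_x$. Summing the formula for $b_e$ over $i$, we obtain
$$\frac{(1+t^2)m}{t}\operatorname{avg}_i b_{(x,i)}=-(1+t^2m^4)W_x+(1+t^2)m^2\operatorname{avg}_iW_{\pi_ix}. \tag{4}$$

Define
$$\Lambda=\langle W_x\rangle=X/n,\qquad V=\langle|W_x|^2\rangle,\qquad B=\langle|b_e|^2\rangle,$$
$$\Phi=V+B,\qquad Y=|\Lambda|+\Phi,\qquad \Theta=(\kappa+|\Lambda|)h.$$
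Averaging (4) over $x$ gives
$$\frac{(1+t^2)m}{t}\langle b_e\rangle=-(1-m^2)(1-u)\Lambda. \tag{5}$$

## 3. The effect of one switching

Let $J$ be the $n\times4$ matrix with columns $\delta_x,\delta_y,\delta_{x'},\delta_{y'}$. Let $\sigma$ and $\hat\sigma$ be the permutation matrices of $(12)(34)$ and $(14)(23)$, and put $K=\hat\sigma-\sigma$. Then $\tilde H=H+tJKJ^T$, even if some of the four vertices coincide. Put $\theta=t/(1-u)$ and
$$\Gamma=J^TGJ,\qquad Q=I+tm\sigma,\qquad S=Q\Gamma Q-mQ,$$
$$\hat\Gamma=J^T\tilde GJ,\qquad \hat Q=I+tm\hat\sigma,\qquad \hat S=\hat Q\hat\Gamma\hat Q-m\hat Q.$$
The diagonal $2\times2$ blocks of $S$ are $S_e$ and $S_{e'}$. The block of $\hat S$ on the indices $\{1,4\}$ is $\tilde S_e$.

**Lemma 4.** *We have*
$$\frac{\det(\tilde H-z)}{\det(H-z)}=\det(I+\theta KS) \tag{6}$$
*and*
$$\hat S=S-\theta SK\hat S=S-\theta S(K-\theta K\hat SK)S. \tag{7}$$
*Both identities remain true when $z$ varies and $m$ is held fixed.*

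*Proof.* Since $\sigma^2=\hat\sigma^2=I$, multiplication gives $\theta QK\hat Q=\theta\hat QKQ=tK$. The resolvent identity gives $t\Gamma K\hat\Gamma=\Gamma-\hat\Gamma$. Also $tmK=\hat Q-Q$. Therefore
$$\begin{aligned}\theta SK\hat S&=(Q\Gamma-m)\,tK\,(\hat\Gamma\hat Q-m)\\&=Q(\Gamma-\hat\Gamma)\hat Q-(\hat Q-Q)\hat\Gamma\hat Q-Q\Gamma(\hat Q-Q)+m(\hat Q-Q)\\&=S-\hat S.\end{aligned}$$
Substituting the transpose of this identity into itself gives the second form of (7).

The left side of (6) is $\det(I+tK\Gamma)$. Now $I+tK\Gamma=\hat Q(I+\theta KS)Q^{-1}$ and $\det\hat Q=\det Q$, which proves (6). No relation between $m$ and $z$ was used. ∎

We next define the quantities that control increments. Put
$$\xi=\|S_e\|,\qquad \xi'=\|S_{e'}\|,\qquad \zeta=\max_{v\in\{x,y\},\,v'\in\{x',y'\}}\big(|G_{vv'}|+\eta|(G^2)_{vv'}|\big).$$
For a directed edge $f$ from $v_1$ to $v_2$, put
$$\nu_f=(|W_{v_1}|^2+|b_f|^2)^{1/2},\qquad k_f=\|J^TG\delta_{v_1}\|^2+\|J^TG\delta_{v_2}\|^2 .$$
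Thus $\Phi=\operatorname{avg}_f\nu_f^2$. Finally put
$$\rho=h^{-1}\operatorname{avg}_f\nu_fk_f,\qquad r=\xi+\xi'+\zeta+\rho,\qquad \chi=(\xi+\zeta)(\xi'+\zeta).$$

**Lemma 5.** *Let $L\ge1$, and write $\lesssim$ for inequality up to a factor $CL^C$. If $|G|_\infty\le L$, then*
$$r\lesssim1,\qquad \langle\zeta^2\rangle\lesssim\Theta,\qquad \langle r^2\rangle\lesssim\Theta+\Phi. \tag{8}$$
*If also $|\tilde G|_\infty\le L$, then*
$$|\tilde b_e-S_{14}|\lesssim t\chi,\qquad |\hat S_{11}-a_e|\lesssim(\xi+\zeta)^2,\qquad |\hat S_{44}-a_{-e'}|\lesssim(\xi'+\zeta)^2, \tag{9}$$
$$|\tilde W_x-W_x|\lesssim tr,\qquad |\tilde\Lambda-\Lambda|+|\tilde\Phi-\Phi|\lesssim th(r+\tilde r). \tag{10}$$

*Proof.* By (3), $\langle\xi^2\rangle\le C\Phi$. Each pair $(v,v')$ in the definition of $\zeta$ is uniform on $[n]^2$. Hence, by (1) and (2),
$$\langle\zeta^2\rangle\le Cn^{-2}\operatorname{Tr}GG^*=C\operatorname{Im}(g+\Lambda)/(n\eta)\le C\Theta.$$
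By (2), $\operatorname{avg}_fk_f\le8Lh$, and $\langle k_f\rangle\le8Lh$ for each $f$. So $\rho\lesssim1$, and Cauchy–Schwarz gives
$$\langle\rho^2\rangle\le8Lh^{-1}\operatorname{avg}_f\nu_f^2\langle k_f\rangle\lesssim\Phi.$$
This proves (8).

Rows 1 and 2 of $S$ have norm $O(\xi+\zeta)$, and rows 3 and 4 have norm $O(\xi'+\zeta)$. So (9) follows from (7).

We have $W_x=(Q^{-1}SQ^{-1})_{11}$ and $\tilde W_x=(\hat Q^{-1}\hat S\hat Q^{-1})_{11}$. Since $\hat Q^{-1}-Q^{-1}=O(t)$ and $\|\hat S-S\|\lesssim tr$, the first bound in (10) follows.

Let a dot denote $\partial_z$ at fixed $m$. Thus $\dot S=QJ^TG^2JQ$, and $\|\dot S\|+\|\dot{\hat S}\|\lesssim1/\eta$. By (7), $(I+\theta KS)^{-1}=I-\theta K\hat S$. The logarithmic derivative of (6) is therefore
$$n(\Lambda-\tilde\Lambda)=2\theta(\dot S_{14}+\dot S_{23}-\dot S_{12}-\dot S_{34})-\theta^2\operatorname{tr}(K\hat SK\dot S).$$
The entries $\dot S_{14},\dot S_{23}$ are $O(\zeta/\eta)$. In the same way, $\dot{\hat S}_{12},\dot{\hat S}_{34}$ are $O(\tilde\zeta/\eta)$. Differentiating (7) gives $\|\dot S-\dot{\hat S}\|\lesssim r/\eta$. Since $\|\hat S\|\lesssim r$, the bound on $\tilde\Lambda-\Lambda$ follows.

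At most four directed edges change their heads. They contribute at most $C(r^2+\tilde r^2)/(nd)\lesssim th(r+\tilde r)$ to $|\tilde\Phi-\Phi|$. For every other edge $f$, the identity
$$\tilde G-G=-tGJ(K-tK\hat\Gamma K)J^TG$$
gives $|\tilde\nu_f-\nu_f|\lesssim tk_f$. By symmetry, also $|\tilde\nu_f-\nu_f|\lesssim t\tilde k_f$. Hence $|\tilde\nu_f^2-\nu_f^2|\lesssim t(\nu_fk_f+\tilde\nu_f\tilde k_f)$. Averaging over $f$ completes (10). ∎

## 4. The averaged law

Fix $\delta\in(0,\gamma/10]$, sufficiently small in terms of $\varepsilon$. In this section and the next we assume:

**(H)** The set $\mathcal D'\subset\mathcal D$ is closed under increasing $\eta$ up to $n$. For some $1\le L\le n^\delta$, we have $|G(z)|_\infty\le L$ overwhelmingly on $\Omega$, uniformly for $z\in\mathcal D'$.

**Proposition 6.** *Under (H), there is $M=CL^C$ such that, for $z\in\mathcal D'$ and $s\ge0$,*
$$\mathbb P(\Omega,\ Y\ge sMh)\le Ce^{-s}+\text{negligible}.$$
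*In particular, $\Phi+Lh\le n^{-\varepsilon/2}$ overwhelmingly on $\Omega$.*

*Proof.* Let
$$\Omega_1=\{\omega,\tilde\omega\in\Omega\},\qquad \Omega_2=\Omega_1\cap\{|G|_\infty,|\tilde G|_\infty\le L\}.$$
By Lemma 5, $|\tilde Y-Y|\le M_0h$ on $\Omega_2$, for some $M_0=CL^C\ge1$. For $M\ge M_0$ and a number $Y_1\ge0$, put
$$F=\exp\Big(-\frac{|Y-Y_1|}{Mh}\Big),\qquad \mathbb E^*\phi=\mathbb E[\mathbf 1_\Omega F\phi],\qquad \|\phi\|_*^2=\mathbb E[\mathbf 1_{\Omega_2}F|\phi|^2],$$
$$\mathcal E_1=\mathbb E^*[\Theta+\Phi],\qquad \mathcal E_2=\mathbb E^*[\Theta+Y^2].$$
In inequalities between expectations, $\lesssim$ now also allows a negligible additive error. All constants are independent of $M$ and $Y_1$.

On $\Omega_2$,
$$F/3\le\tilde F\le3F,\qquad |\tilde F-F|\lesssim t(r+\tilde r)F. \tag{11}$$
By the involution and (8), it follows that $\|r+\tilde r\|_*^2\lesssim\mathcal E_1$.

Suppose $|\phi_1|,|\phi_2|\le C(1+|G|_\infty)^C$. Then
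$$t^{-1}|\mathbb E^*\phi_1-\mathbb E^*\phi_2|\lesssim\mathbb E^*\Theta+t^{-1}\mathbb E\big[\mathbf 1_{\Omega_1}|\tilde F\tilde\phi_1-F\phi_2|\big]. \tag{12}$$
Indeed, by Lemma 3 and (1), replacing $\mathbf 1_\Omega$ by $\mathbf 1_{\Omega_1}$ on the left costs $\lesssim n^{-1}\mathbb E^*1\lesssim\mathbb E^*\Theta$. In the dense case it costs nothing. Then apply the involution to the term containing $\phi_1$.

In each use of (12) we may replace $\Omega_1$ by $\Omega_2$, however large $d$ is. The difference of the two events has negligible probability. Moreover, Lemma 5 always holds with $L=n$, so every increment that we divide by $t$ is at most $tn^C$.

*Step 1: the off-diagonal variables.* Put $B_i=\operatorname{avg}_x|b_{(x,i)}|^2$. Given $\omega$ and $i$, the variables $\xi,\xi'$ are independent. So (3) gives
$$\langle\xi^2\xi'^2\rangle\le C(V^2+\operatorname{avg}_iB_i^2). \tag{13}$$
Since $B_i\le2dB$, we get $t^2\langle\xi^2\xi'^2\rangle\le C\Phi^2$.

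Apply (12), multiplied by $t$, with $\phi_1=|b_e|^2$ and $\phi_2=0$. Using (9), $|S_{14}|\le C\zeta$ and $\chi\lesssim\xi\xi'+\zeta$, we obtain
$$\mathbb E^*B\lesssim\mathbb E^*\Theta+\|\zeta+t\xi\xi'\|_*^2\lesssim\mathcal E_2. \tag{14}$$
Now use (13) again, this time with $B_i\lesssim1$. Together with (14) it gives $\|\chi+\zeta\|_*^2\lesssim\mathcal E_2$.

*Step 2: integration by parts.* Let $\phi$ be either $\overline{W_x}$ or $\phi_0:=\overline\Lambda/\max(|\Lambda|,h)$. Neither depends on $x'$. By (10), $|\tilde\phi-\phi|\lesssim t(r+\tilde r)$ on $\Omega_2$.

Apply (12) with $\phi_1=b_e\phi$ and $\phi_2=S_{14}\phi$. By (2), the average of $S_{14}$ over $x'$ is $O(t/n)$, so $t^{-1}|\mathbb E^*\phi_2|\lesssim\mathbb E^*\Theta$. On $\Omega_2$, (9) and (11) give
$$|\tilde F\tilde b_e\tilde\phi-FS_{14}\phi|\lesssim tF\big(\chi|\tilde\phi|+\zeta(r+\tilde r)\big).$$
For $\phi=\overline{W_x}$, use $|\tilde\phi|\lesssim r$ and Cauchy–Schwarz. For $\phi=\phi_0$, use $|\tilde\phi|\le1$, $\chi\le r^2$ and $\zeta\le r$. We obtain
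$$t^{-1}|\mathbb E^*[b_e\overline{W_x}]|\lesssim\sqrt{\mathcal E_1\mathcal E_2},\qquad t^{-1}|\mathbb E^*[b_e\phi_0]|\lesssim\mathcal E_1. \tag{15}$$

*Step 3: the two sides of an edge decorrelate.* Apply (12), multiplied by $t$, with $\phi_1=a_e\overline{a_{-e}}$ and $\phi_2=a_e\overline{a_{-e'}}$. Here $\tilde\phi_1=\hat S_{11}\overline{\hat S_{44}}$. By (9) and (11),
$$|\tilde F\tilde\phi_1-F\phi_2|\lesssim F\chi(r+\tilde r)\quad\text{on }\Omega_2.$$
Given $\omega$ and $i$, the two factors of $\phi_2$ are independent. By (3), each has mean $O(|\Lambda|+B_i^{1/2})$. Hence $|\langle\phi_2\rangle|\le C(|\Lambda|^2+B)$, and
$$|\mathbb E^*[a_e\overline{a_{-e}}]|\lesssim\mathcal E_2+\sqrt{\mathcal E_1\mathcal E_2}.$$

Let $U=\langle\overline{W_x}W_y\rangle$, which is real by edge reversal. Applying (3) to $e$ and $-e$ gives
$$|1-u|^2\big((1+|u|^2)U-2(\operatorname{Re}u)V\big)=|1+u|^2\langle a_e\overline{a_{-e}}\rangle+O(\sqrt{B\Phi}).$$
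Put $\alpha=2\operatorname{Re}u/(1+|u|^2)$, so that $|\alpha|\le3/5$. Using (14), we conclude that
$$|\mathbb E^*[U-\alpha V]|\lesssim\mathcal E_2+\sqrt{\mathcal E_1\mathcal E_2}. \tag{16}$$

*Step 4: closing the estimate.* Multiply (4) by $\overline{W_x}$ and apply $\mathbb E^*$. By (15) and (16),
$$\big|1-(1+t^2)\alpha m^2+t^2m^4\big|\ \mathbb E^*V\lesssim\mathcal E_2+\sqrt{\mathcal E_1\mathcal E_2}.$$
The real polynomial $w^2-(1+t^2)\alpha w+t^2$ has both roots in the open unit disc, because $t^2<1$ and $|\alpha|<1$. So the coefficient on the left does not vanish on the compact set $|m|\le1$, $|\alpha|\le3/5$, $0\le t^2\le1/3$. It is therefore at least $c$. With (14) we get $\mathcal E_1\lesssim\mathcal E_2+\sqrt{\mathcal E_1\mathcal E_2}$, and hence $\mathcal E_1\lesssim\mathcal E_2$.

Next, $\Lambda\phi_0\ge|\Lambda|-h$. So (5) and (15) give $\kappa\,\mathbb E^*|\Lambda|\lesssim\mathcal E_1$. Also $\kappa\le2$, and $\Theta\le2\kappa h+Y^2$ by (1). Altogether, for some $M_1=CL^C\ge M_0$,
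$$\mathbb E^*Y\le M_1\mathbb E^*\big[h+Y^2/\kappa\big]+\text{negligible}. \tag{17}$$

*Step 5: tails.* Take $M=4M_1$, $Y_0=\kappa/(2M_1)$ and $0\le Y_1\le Y_0/2$. By (1) and the choice of $\delta$, $Y_0/(Mh)\ge n^{\varepsilon/2}$. Thus $F$ is negligible on $\{Y>Y_0\}$. On $\{Y\le Y_0\}$ we have $M_1Y^2/\kappa\le Y/2$. So (17) gives
$$\mathbb E^*Y\le\tfrac12Mh\,\mathbb E^*1+\text{negligible}.$$
By Markov's inequality, $\mathbb E^*1\le2\mathbb E^*\mathbf 1_{Y<Mh}+\text{negligible}$. On $\{Y<Mh\}$ we have $F\le\exp(1-Y_1/(Mh))$. Therefore
$$\mathbb P(\Omega,\ |Y-Y_1|\le Mh)\le3\,\mathbb E^*1\le C\exp\big(-Y_1/(Mh)\big)+\text{negligible}. \tag{18}$$

On the vertical segment from $z$ to $E+\mathrm in$, the function $Y-Y_0/2$ is $n^5$-Lipschitz. It is negative at the top, where $Y\le C/n$. If it is nonnegative at $z$, then $|Y-Y_0/2|\le1/n\le Mh$ at some point of a fixed grid of mesh $n^{-7}$. By (18) and a union bound, $Y(z)<Y_0(z)/2$ overwhelmingly on $\Omega$.

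Finally, sum (18) over $Y_1=(s+j)Mh\le Y_0/2$, $j=0,1,\dots$. ∎

## 5. Bounding the entries

For an edge $e$ from $x$ to $y$, put $w_e=\delta_y+tm\delta_x$ and $\psi_e=Gw_e$. Using $z+m=-1/m$, we find
$$t\sum_iw_{(o,i)}=(H-z)\delta_o-\delta_o/g,\qquad t\sum_{e\to f}w_f=(H-z)\delta_y-w_e/m.$$
Here $e\to f$ means that $f$ has tail $y$ and $f\ne-e$. Apply $G$ and iterate. For every $\ell\ge1$,
$$G\delta_o=g\sum_{k=0}^{\ell-1}(-tm)^k\sum_{|\mathfrak w|=k}\delta_{\operatorname{end}(\mathfrak w)}-gt(-tm)^{\ell-1}\sum_{|\mathfrak w|=\ell}\psi_{e(\mathfrak w)}. \tag{19}$$
The sums run over non-backtracking walks $\mathfrak w$ from $o$, and $e(\mathfrak w)$ is the last edge.

**Lemma 7.** *Suppose $\omega$ and $\omega^*$ differ by switching the pairs $e_j=(x_j,i_j)$, $e_j'=(x_j',i_j)$, for $1\le j\le p$. If $p>1$, assume that these are $2p$ distinct undirected edges. Mark quantities computed in $\omega^*$ with a star. Then, for every vertex $v$,*
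$$|\psi_{e_j}(v)-\psi^*_{e'_j}(v)|\le Cpt\,|G|_\infty\big(\|S^*_{e'_j}\|+\max|G^*_{aa'}|\big).$$
*Here $a$ ranges over the ends of $e_j'$, and $a'$ over the ends of the other $2p-1$ edges, all in $\omega^*$.*

*Proof.* Write $H=H^*+t\sum_kJ_kKJ_k^T$, with $J_k$ formed in $\omega^*$ as in Section 3. Let $\mathbf e_4$ be the fourth coordinate vector, and let $S^*$ be the $4\times4$ matrix of the $j$th pair. Since $w^*_{e_j'}=J_jQ\mathbf e_4$, we have $J_j^T\psi^*_{e'_j}=m\mathbf e_4+Q^{-1}S^*\mathbf e_4$. Also $w^*_{e'_j}+tmJ_jK\mathbf e_4=w_{e_j}$. Hence
$$(H-z)\psi^*_{e'_j}=w_{e_j}+tJ_jKQ^{-1}S^*\mathbf e_4+t\sum_{k\ne j}J_kKJ_k^T\psi^*_{e'_j}.$$
Apply $G$. ∎

**Proposition 8.** *Under (H), $|G(z)|_\infty\le10$ overwhelmingly on $\Omega$, uniformly for $z\in\mathcal D'$.*

*Proof.* It suffices to treat one entry $G_{vo}$. Let $p$ be an arbitrary fixed positive integer.

*Dense case.* Fix $x=o$ and keep $i,x'$ random. Put $T=G_{vo}-g\mathbf 1_{v=o}$ and $P=\overline T|T|^{2p-2}$. By (19) with $\ell=1$ and the involution,
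$$\mathbb E|T|^{2p}\le Ct^{-1}\Big|\mathbb E\big[\psi_{e'}(v)P+\psi_{e'}(v)(\tilde P-P)+(\tilde\psi_e(v)-\psi_{e'}(v))\tilde P\big]\Big|.$$
The average of $\psi_{e'}(v)$ over $x'$ is $O(t/n)$. The resolvent identity and Lemma 7 give
$$|\tilde T-T|\le Ct|G|_\infty|\tilde G|_\infty,\qquad |\tilde\psi_e(v)-\psi_{e'}(v)|\le Ct|\tilde G|_\infty(\xi'+\zeta).$$
By (2) and Proposition 6, the mean squares over $(i,x')$ of $\psi_{e'}(v)$, $\xi'$ and $\zeta$ are overwhelmingly at most $Cn^{-\varepsilon/2}$. Hence
$$\mathbb E|T|^{2p}\le C_pL^Cn^{-\varepsilon/4}\,\mathbb E(|T|+tL^2)^{2p-2}+\text{negligible}.$$
Young's inequality gives $\mathbb E|T|^{2p}\le C_p\big(n^{-\varepsilon p/5}+(tL^2)^{2p}\big)$. Since $tL^2\le n^{-\gamma/4}$ and $p$ is arbitrary, $|T|\le1$ overwhelmingly.

*Sparse case.* Take $\ell$ as in Section 2 and put $\tau=t^\ell$. Then $\frac12n^{-2\gamma}\le\tau^2\le n^{-\gamma}$.

On $\Omega$, the graph traced by walks of length at most $\ell$ from $o$ has at most one cycle. Otherwise, two edges outside a breadth-first tree would give a tangle with at most $4\ell+2$ edges. This has two consequences for non-backtracking walks from $o$ of length at most $\ell$.

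* At most two walks of a given length end at a given vertex.
* A walk can repeat an undirected edge only if that edge lies on the cycle, or on the path from $o$ to the cycle. The cycle and this path contain at most $3\ell+1$ vertices.

Call a walk of length $\ell$ *bad* if $|\psi_{e(\mathfrak w)}(v)|>\tau^2$. Call a tuple of such walks *separated* if each last edge is traversed exactly once in the whole tuple, counting both directions.

At most $6\ell+2$ walks repeat their own last edge. Each walk contains the last edges of at most $2\ell+2$ walks. By Turán's theorem, any $17p\ell$ bad walks therefore contain a separated $p$-tuple. If $|G|_\infty\le L$ and there are fewer than $17p\ell$ bad walks, (19) gives
$$|G_{vo}|\le\frac32\Big(\frac2{1-t}+2\tau+34p\ell L\tau\Big)\le10.$$
It remains to bound the probability of a separated bad $p$-tuple.

Fix $p$ reduced words of length $\ell$. There are at most $n^{5\gamma p}$ choices. Let $\mathcal A$ be the event that $\Omega$ holds, $|G|_\infty\le L$, there are at most $n^{1/5}$ special vertices, and these words trace a separated bad tuple from $o$. Let $e_j=(x_j,i_j)$ be their last edges.

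For $\omega\in\mathcal A$, at least half of all tuples $(x_1',\dots,x_p')$ consist of non-special vertices at distance more than $3R$ from $o$ and from one another. For such a tuple, switch every $e_j$ with $e_j'=(x_j',i_j)$, and call the result $\omega^*$. Earlier switchings do not change the ball of radius $R+1$ around $x_j'$. So Lemma 3(b), applied $p$ times, gives $\omega^*\in\Omega$.

By separation, the first $\ell-1$ steps of every walk are unchanged. Thus the $x_j$ can be read off from $\omega^*$ by following the words. The map $(\omega,(x_j'))\mapsto(\omega^*,(x_j'))$ is therefore injective.

Put $\vartheta=\tau^2/(C_pL)$. By Lemma 7, every index $j$ has a *witness* in $\omega^*$ of one of two types:

1. $\|S^*_{e_j'}\|\ge\vartheta$, or $|G^*_{aa'}|\ge\vartheta$ where $a$ is an end of $e_j'$ and $a'$ is $v$ or an end of some $e_k$;
2. $|G^*_{aa'}|\ge\vartheta$, where $a$ is an end of $e_j'$ and $a'$ is an end of $e_k'$ for some $k\ne j$.

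By injectivity,
$$\mathbb P(\mathcal A)\le2\,\mathbb P(\omega^*\in\Omega,\ \text{every } j \text{ has a witness}),$$
where now $\omega^*$ and the $x_j'$ are uniform and independent.

Overwhelmingly on $\Omega$, $\omega^*$ satisfies $|G^*|_\infty\le L$ and $\Phi^*+Lh\le n^{-\varepsilon/2}$. Fix such an $\omega^*$. By (2) and Markov's inequality, each witness event for $j$ has probability at most
$$C_p\,d\,n^{-\varepsilon/2}\vartheta^{-2}\le n^{-\varepsilon/4}$$
over $x_j'$, whatever the other $x_k'$ are.

Fix the type, and the partner $k$ in type 2, for each $j$. Form the graph on $[p]$ that joins partners. An isolated vertex has a witness of type 1 and contributes a factor $n^{-\varepsilon/4}$. A component of size $b\ge2$ contributes $b-1\ge b/2$ such factors, as one sees by integrating out the leaves of a spanning tree one at a time. Hence
$$\mathbb P(\mathcal A)\le C_pn^{-\varepsilon p/8}+\text{negligible}.$$
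Summing over the words gives $O_p(n^{-\varepsilon p/10})$, and $p$ is arbitrary. ∎

**Proof of Theorem 2.** Since $|\partial_\eta G_{xy}|\le|G|_\infty/\eta$, the function $\eta\mapsto\eta|G(E+\mathrm i\eta)|_\infty$ is nondecreasing.

Let $\mathcal D_k=\mathcal D\cap\{\eta\ge n^{-k\delta/2}\}$. On $\mathcal D_0$ we have $|G|_\infty\le1$. Suppose $|G|_\infty\le10$ overwhelmingly on $\Omega$ for $z\in\mathcal D_k$. By monotonicity, (H) holds on $\mathcal D_{k+1}$ with $L=10n^{\delta/2}$. Proposition 8 then restores the bound $10$ on $\mathcal D_{k+1}$.

After $\lceil2/\delta\rceil$ steps we have covered $\mathcal D$. Now apply Proposition 6 with $L=10$, and use $|X|\le nY$ and Lemma 3(a). ∎

## 6. Proof of Theorem 1

Fix a smooth probability density $\varphi$ supported in $[-1,1]$. For any kernel $\mathsf k$, write $\mathsf k_\eta(x)=\eta^{-1}\mathsf k(x/\eta)$. If $\mathsf k$ is smooth, compactly supported and has integral zero, then
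$$\|f'*\mathsf k_\eta\|_{L^1}\le C_{\mathsf k}\eta^\beta\|f\|_\beta,\qquad \|f'-f'*\varphi_\eta\|_{L^1}\le\eta^\beta\|f\|_\beta. \tag{20}$$

**Lemma 9.** *For each $\beta$ there is a tight sequence $\Xi_n$ such that $|N_n(f)|\le\Xi_n\|f\|_\beta$ for all $f\in\mathcal F_\beta$ supported in $(-2.08,2.08)$.*

*Proof.* Apply Theorem 2 with $\varepsilon=\beta/8$. Since $\eta|X|\le2n$, it gives $\|\mathbf 1_\Omega\,\eta X(z)\|_{L^p}\le C_p$ for $z\in\mathcal D$ with $\eta\le1$.

Now suppose $|E|\le2.2$, $\eta\le1$ and $z\notin\mathcal D$. Let $z_*=E+\mathrm i\eta_*$ be the lowest point of $\mathcal D$ above $z$. Since $|z_*^2-4|\ge\eta_*$, we have $\eta_*\le n^{-1/2}$. By (1), $n\eta_*\operatorname{Im}g(z_*)\le3n^\varepsilon$.

For the Stieltjes transform of a positive measure, $\eta$ times the imaginary part increases with $\eta$. Hence, for $\eta'\le\eta_*$,
$$|X'(E+\mathrm i\eta')|\le\frac{\operatorname{Im}(\operatorname{Tr}G+ng)(E+\mathrm i\eta')}{\eta'}\le\frac{\eta_*|X(z_*)|+6n^\varepsilon}{\eta'^2}.$$
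Integrate this bound and use $n^\varepsilon\le\eta^{-2\varepsilon}$. We obtain, for all $|E|\le2.2$ and $0<\eta\le1$,
$$\|\mathbf 1_\Omega X(z)\|_{L^p}\le C_p\,\eta^{-1-\beta/4}.$$

Let $\Xi$ be the supremum of $\eta^{1+\beta/2}|X(z)|$ over $|E|\le2.1$ and $0<\eta\le0.1$. Subharmonicity of $|X|^p$ on discs of radius $\eta/2$ gives
$$\mathbb E[\mathbf 1_\Omega\Xi^p]\le C_p\int_0^1\eta^{p\beta/4-2}\,d\eta.$$
The integral is finite for $p>4/\beta$, so $\Xi$ is tight.

By mollification it suffices to treat smooth $f$. Consider the extension
$$\hat f(E+\mathrm i\eta)=(f*\varphi_\eta)(E)+\mathrm i\eta\,(f'*\varphi_\eta)(E).$$
Differentiation gives $2\bar\partial\hat f=f'*\mathsf k_\eta$, where $\mathsf k=\mathrm i\varphi'-\mathrm ix\varphi+(x\varphi)'$. Choosing $\varphi$ even makes $\int\mathsf k=0$.

Let $\chi_0(\eta)$ be a smooth cutoff that equals $1$ near $0$ and vanishes for $\eta\ge0.02$. Since $f(\lambda_1)=0$, the Helffer–Sjöstrand formula gives
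$$N_n(f)-\int f\,d\mu_d=\frac2\pi\operatorname{Re}\int_{\eta>0}\bar\partial(\chi_0\hat f)\,X\,dE\,d\eta.$$
By (20), the right side has modulus at most $C\,\Xi\|f\|_\beta\big(1+\int_0^1\eta^{\beta/2-1}d\eta\big)$. Take $\Xi_n=C_\beta(1+\Xi)$. ∎

**Lemma 10.** *For $f\in\mathcal F_\beta$, the series $Z(f)$ converges almost surely, and $\mathbb E|Z(f)|\le C_\beta\|f\|_\beta$.*

*Proof.* Integration by parts gives
$$c_k(f)=\frac1{\pi k}\int f's_k,\qquad s_k(x)=\sin\big(k\arccos(x/2)\big)\mathbf 1_{|x|\le2}. \tag{21}$$
The function $s_k$ is bounded by $1$ and has an antiderivative bounded by $C/k$. Split $f'$ into $f'*\varphi_{1/k}$ and a remainder, and integrate the first part by parts. Then (20) gives $|c_k(f)|\le Ck^{-1-\beta}\|f\|_\beta$.

In both regimes $Z_k=Z_k'+Z_k''$, where the $Z_k'$ are independent and centred with variance at most $4k$, and $\mathbb E|Z_k''|\le C$. For fixed $d$, take
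$$Z_k'=2kt^k(C_k-\mathbb EC_k),\qquad Z_k''=t^k\sum_{j\mid k,\ j<k}2jC_j. \tag{22}$$
Since $\sum k\,c_k^2\le C_\beta\|f\|_\beta^2$ and $\sum|c_k|\le C_\beta\|f\|_\beta$, the claims follow. ∎

**Lemma 11.** *Theorem 1(a) holds for polynomials.*

*Proof.* The functional $N_n$ vanishes on constants, and $\Gamma_k(\lambda_1)=t^ka(d,k)$. By (I2),
$$N_n\big(2T_k(\cdot/2)\big)=t^k\sum_w(\operatorname{fix}(w)-1). \tag{23}$$
For fixed $d$, the lemma now follows from (I2).

To treat $d\to\infty$, consider a mixed moment of the variables (23) of total degree $k$. It equals
$$t^k\sum\mathbb E\prod_j(\operatorname{fix}(w_j)-1).$$
Now $\operatorname{fix}(w)-1$ is the trace of $w$ on $\mathbf 1^\perp$, where a uniform permutation matrix has mean zero. So a term vanishes if some generator occurs exactly once in the whole tuple.

Group the other tuples according to their pattern up to renaming generators. The number of patterns is bounded in terms of $k$. A pattern with $b$ generators has $b\le k/2$, so its total weight is at most $t^kd^b\le1$.

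For each pattern, the expectation is independent of $d$ and converges as $n\to\infty$. To see this, classify fixed points by the graph that their trajectories trace, as in [DJPP, Lemma 7]. This writes each $\mathbb E\prod\operatorname{fix}(w_j)$ as a finite sum of terms $(n)_v/\prod_i(n)_{e_i}$, where $v$ counts vertices and $e_i$ counts edges labelled $i$. The words are cyclically reduced, so the graph has minimum degree at least two, and $v\le\sum e_i$.

Thus all mixed moments converge as $n\to\infty$, uniformly in $d$. By (I2) and uniform integrability, their limits are the moments of the variables $Z_k$ for fixed $d$. As $d\to\infty$, (22) and the Poisson central limit theorem show that these converge to the moments of the stated Gaussians. The method of moments finishes the proof. ∎

**Proof of (a) and (b).** By (I1), multiplying test functions by a fixed cutoff that equals $1$ near $[-2,2]$ leaves $N_n$ unchanged with probability tending to one. This multiplication is bounded on $\mathcal F_\beta$ and does not change $Z$. So we may assume that $f\in\mathcal F_\beta$ is supported in $[-2.05,2.05]$.

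By (20) and the definition of the norm, for $\eta\le1$,
$$\|f-f*\varphi_\eta\|_{\beta/2}\le C\eta^{\beta/2}\|f\|_\beta. \tag{24}$$
Let $\chi_1$ be smooth, equal to $1$ on $[-2.06,2.06]$, and supported in $(-2.08,2.08)$. By (24) and polynomial approximation in $C^2$, there are polynomials $P_j$ with $\|f-\chi_1P_j\|_{\beta/2}\to0$.

By Lemma 11 and (I1), $N_n(\chi_1P_j)\Rightarrow Z(\chi_1P_j)$ for each $j$. Lemmas 9 and 10, with exponent $\beta/2$, let us send $j\to\infty$. This proves (a).

By linearity, (a) gives convergence of finite-dimensional distributions. By (24) and Arzelà–Ascoli, the cut-off unit ball of $\mathcal F_\beta$ is totally bounded in $\|\cdot\|_{\beta/2}$. Lemma 9 gives asymptotic equicontinuity in that norm. These three facts imply (b) [VW, Theorems 1.5.4 and 1.5.7]. ∎

**Proof of (c).** Let $\mathcal X$ be the Banach space of absolutely continuous functions supported in $[-2,2]$, with norm $\|f'\|_{L^1}$. Let $\Delta_n$ be the difference of two independent copies of $N_n$, and define $\Delta$ in the same way from $Z$.

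Suppose (c) is false. Then $\Delta_n(f)$ is tight for every $f\in\mathcal X$. So the closed sets
$$\Big\{f:\ \sup_n\mathbb P(|\Delta_n(f)|>k)\le1/10\Big\},\qquad k\ge1,$$
cover $\mathcal X$. By Baire's theorem, one of them contains a ball. By linearity, there is then a constant $A$ with $\sup_n\mathbb P(|\Delta_n(f)|>A)\le1/5$ whenever $\|f'\|_{L^1}\le2$. By (a), every smooth such $f$ satisfies
$$\mathbb P(|\Delta(f)|>A)\le1/5. \tag{25}$$

Choose smooth $f_j\in\mathcal X$ with $\|f_j'\|_{L^1}=2$ that converge boundedly almost everywhere to $\mathbf 1_{[0,1]}$. The limit has coefficients $(\sin\frac{k\pi}2-\sin\frac{k\pi}3)/(\pi k)$. By Fatou's lemma, $\sum_kk\,c_k(f_j)^2\to\infty$. In the Gaussian case this contradicts (25).

For fixed $d$, (21) gives $|c_k(f_j)|\le1/k$. With $C_k'$ independent copies of the $C_k$, we have
$$\Delta(f_j)=\sum_k\alpha_k(C_k-C_k'),\qquad \alpha_k=2k\sum_{l\ge1}c_{lk}(f_j)t^{lk}=2k\,c_k(f_j)t^k+O(t^{2k}).$$
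This variable is infinitely divisible, with uniformly bounded jumps. Its variance is at least $2\sum_kk\,c_k(f_j)^2-C$, which tends to infinity. After division by its standard deviation, all cumulants of order at least three tend to zero, so it converges to a standard Gaussian. This again contradicts (25). ∎
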